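\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PP}{\mathbf P}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}

\title[Point defects for arbitrary surfaces]{Point Defects of Minimizing Harmonic Maps into Arbitrary Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on the singularities of energy-minimizing harmonic maps. The first holds for every closed target manifold: the cone in $\R^3$ over a multiply covered conformal sphere is never minimizing. The second classifies the minimizing tangent maps from $\R^3$ into a closed surface with an arbitrary smooth metric. For a sphere or a projective plane there is exactly one non-constant tangent map up to $\mathrm O(3)$, namely the cone over the conformal parametrization whose energy density has center of mass zero. In particular, point defects have degree $\pm1$ for every metric on $\Sp^2$. Brezis--Coron--Lieb proved this for the round metric by averaging over the rotations of the target, and Tai--Yu treated a boundary problem in which only planar rotations survive. In our problem the target has no symmetry. We polarize the covering map, move the center of only one of its sheets, and average over the direction of motion. The resulting change of energy is computed exactly, and it is negative by Jensen's inequality.
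\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An energy-minimizing map from a three-dimensional domain into a closed manifold is smooth away from isolated points \cite{SU82}. Its blow-ups at such a point are cones over harmonic two-spheres. These spheres are plentiful, since each of them can be composed with any rational function. The classification problem asks which of them actually occur.

\subsection{Background and related works}
For the round target $\Sp^2$, the answer is due to Brezis--Coron--Lieb \cite{BCL86}: the only non-constant minimizing tangent maps are $Qx/|x|$ with $Q\in\mathrm O(3)$. To exclude higher degrees, they deform the cone by M\"obius dilations of the target and average the resulting inequality over $\SO(3)$. They then move the singular point to show that a degree one tangent map is an isometry. This theorem underlies the Liouville theorem and the counting of defects by Almgren--Lieb \cite{AL88}, and the description of the singular set in dimension four by Hardt--Lin \cite{HL90}.

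The later classifications known to us also concern very symmetric targets. Nakajima \cite{N06} treats maps from $\R^4$ to the round $\Sp^3$. Li \cite{L26} treats maps from $\R^n$ to the round $\Sp^{n-1}$, $4\le n\le 7$, with generic boundary data. Millot--Pegon \cite{MP20} treat $1/2$-harmonic maps from the plane to the circle. Following Fujioka \cite{F93}, Gianocca--Guerra--Ziener \cite{GGZ26} recently classified the minimizing tangent maps with an isolated singularity from $\R^3$ and $\R^4$ into $\mathbb{CP}^n$ with the Fubini--Study metric. On $\R^3$ they use separate competitors for non-holomorphic spheres, for degree at least three, and for degree two. One of their computations is carried out in prolate spheroidal coordinates, which are adapted to two centers, as our competitor is.

Our starting point is the work of Tai--Yu \cite[Section 6.2]{TY26} on boundary defects under tangential anchoring, where the available symmetry drops from $\SO(3)$ to $\SO(2)$. They represent the tangent map by a rational function, average a comparison inequality over the rotations that remain, and use a moving-center variation to recover the information that the smaller group loses.

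Here we remove the symmetry of the target altogether. For a general metric $g$ on $\Sp^2$, the energy bounds of \cite{HKL88,HL87} control the degree of a defect only by a constant depending on $g$. The finer structure theory of Simon \cite{S96b} covers the round metric and the metrics close to it. For general targets, Mi\'skiewicz \cite{M20} describes the part of the singular set that has indecomposable homotopy type and nearly least density. To our knowledge, it has remained open whether some metric on $\Sp^2$ admits a minimizing defect of degree at least two, and whether a multiply covered sphere can be the link of a minimizing cone in some target. We answer both questions in the negative.

\subsection{Setting and main results}
Let $N$ be a closed connected smooth Riemannian manifold, isometrically embedded in a Euclidean space, and let $\Omega\subset\R^n$ be open. We put
\[
\mathcal E(u;U):=\int_U|\nabla u|^2 .
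\]
A map $u\in H^1_{\rm loc}(\Omega;N)$ is a \emph{minimizer} if, on every ball $B\Subset\Omega$, it minimizes $\mathcal E(\cdot\,;B)$ among the $N$-valued maps with the same trace. A \emph{minimizing tangent map} is a $0$-homogeneous minimizer on $\R^n$. When $n=3$, it has the form
\[
\widehat\psi(x):=\psi(x/|x|),
\]
where $\psi:\Sp^2\to N$ is smooth and harmonic, and hence weakly conformal.

\begin{thm}\label{thm A}
Let $N$ be a closed Riemannian manifold of any dimension. Suppose $\varphi:\Sp^2\to N$ is smooth, non-constant and weakly conformal, and $f:\Sp^2\to\Sp^2$ is a rational map of degree $d\ge2$. Then $\widehat{\varphi\circ f}$ is not a minimizer.
\end{thm}

Now let $N$ be a surface. Unless $N$ is diffeomorphic to $\Sp^2$ or $\mathbb{RP}^2$, it carries no non-constant harmonic sphere, so all minimizing tangent maps on $\R^3$ are constant. In the two remaining cases, the uniformization theorem provides conformal covering maps $\Sp^2\to N$. We call a map $\psi:\Sp^2\to N$ \emph{balanced} if
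\[
\int_{\Sp^2}y\,|\nabla\psi(y)|^2\dd\sigma(y)=0 .
\]

\begin{thm}\label{thm B}
Let $N$ be diffeomorphic to $\Sp^2$ or $\mathbb{RP}^2$ and carry an arbitrary smooth metric. Denote by $A_N$ the area of its universal cover. Then the following statements hold.
\begin{itemize}
\item[$(1).$] There is a balanced conformal covering map $\psi_N:\Sp^2\to N$, unique up to composition on the right with $\mathrm O(3)$. The non-constant minimizing tangent maps from $\R^3$ to $N$ are exactly the maps $\widehat\psi_N\circ Q$ with $Q\in\mathrm O(3)$.
\item[$(2).$] If $\Omega\subset\R^3$, then every singular point of a minimizer $u:\Omega\to N$ has density $2A_N$. The restriction of $u$ to a small sphere about that point generates $\pi_2(N)\cong\mathbb Z$.
\item[$(3).$] Every non-constant minimizer on $\R^3$ has the form $\widehat\psi_N(Q(x-x_0))$ with $Q\in\mathrm O(3)$ and $x_0\in\R^3$. There is $c_N>0$ such that any two distinct singular points $x,y$ of a minimizer on a domain $\Omega\subsetneq\R^3$ satisfy $|x-y|\ge c_N\dist(x,\partial\Omega)$.
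\item[$(4).$] Let $n\ge4$ and $\gamma\in(0,1)$. The singular set of a minimizer on $\Omega\subset\R^n$ is the disjoint union of an $(n-3)$-dimensional $C^{0,\gamma}$ submanifold and a relatively closed set of Hausdorff dimension at most $n-4$.
\end{itemize}
\end{thm}

For example, the anisotropic exchange energy $\int|\nabla u_1|^2+|\nabla u_2|^2+\kappa^2|\nabla u_3|^2$ of a unit vector field is the Dirichlet energy of a map into an ellipsoid. Its minimizers therefore have only defects of degree $\pm1$, for every $\kappa>0$.

The new content lies in Theorem \ref{thm A} and Item (1). Once these are known, Items (2)--(4) follow by the arguments of \cite{AL88,HL90,M20}, which we include for completeness. In Item (4) we do not claim the $C^{1,\mu}$ regularity that \cite{S96b} gives near the round metric.

\subsection{Challenges and main ideas}\

\vspace{0.3pc}\noindent\textit{Challenge 1}: The target has no rotations to average over. We keep the scheme of \cite{TY26}, which combines an averaged comparison inequality with a moving center, but we take the average in the domain. A translation of the whole cone only detects the center of mass. We therefore move just one of the $d$ sheets. Laguerre's polar derivative \cite{Ma66} extends $\varphi\circ f$ from the diagonal of $\Sp^2\times\Sp^2$ to a map $F(p,q)$ that has degree $d-1$ in $p$ and degree one in $q$. Our competitor is
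\[
u_a(x)=F\Big(\frac{x}{|x|},\frac{x-a}{|x-a|}\Big),\qquad |a|=1,
\]
and we average over $a$. Polynomials built from the directions to several centers also appear, for another purpose, in \cite{A00}.

\vspace{0.3pc}\noindent\textit{Challenge 2}: The energy of $u_a$ involves an unknown conformal factor. We write the metric as the Laplacian of the logarithmic potential of its area measure. The energy then becomes an integral over the points $w$ of the target, as in the co-area method of Almgren--Browder--Lieb \cite{ABL88}. Because polarization is linear, the contribution of $w$ depends only on the fiber $f^{-1}(w)$, and not on the metric.

\vspace{0.3pc}\noindent\textit{Challenge 3}: There is no room for a lossy estimate. The area measure may concentrate near a value whose fiber is a single point, and such a fiber gains no energy. Proposition \ref{prop id} is therefore an identity. It expresses the contribution of $w$ as the integral of an explicit function $\Phi$ of a logarithmic derivative. This derivative is the mean of $d$ terms, one for each point of the fiber. The function $\Phi$ turns out to be strictly convex, so Jensen's inequality treats all $d\ge2$ at once.

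\subsection{Notations}
\begin{itemize}
\item[(1).] $B_r(x)$ is an open ball and $B_r:=B_r(0)$. We write $\sigma$ for the area measure of the unit sphere $\Sp^2$, and $\fint$ for an average. The symbols $\mathrm dR$ and $\mathrm d\xi$ denote the invariant probability measures on $\SO(3)$ and on $\Sp^3\subset\C^2$.
\item[(2).] We identify $\Sp^2$ with $\mathbb{CP}^1$ and write $[\xi]$ for the line through $\xi\in\C^2\setminus\{0\}$. The complex structure on $T_p\Sp^2$ is $Jv=p\times v$. For $\xi,\eta\in\Sp^3$ we have $|\langle\xi,\eta\rangle|=\cos\big(\tfrac12\dist([\xi],[\eta])\big)$. We put $\xi^\perp:=(-\overline{\xi_2},\overline{\xi_1})$.
\item[(3).] For $w\in\mathbb{CP}^1$, $\ell_w$ is a linear form on $\C^2$ of norm one with kernel $w$. Its phase never matters. If $\xi\in\Sp^3$ and $\vartheta=\dist(w,[\xi])$, then $|\ell_w(\xi)|=\sin(\vartheta/2)$ and $|\ell_w(\xi^\perp)|=\cos(\vartheta/2)$.
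\item[(4).] For an angle $\delta\in(0,\pi)$ we abbreviate
\[
s:=\sin\delta,\qquad c:=\cos\delta,\qquad \lambda:=\pi-\delta,\qquad t:=\cot(\delta/2)=\tan(\lambda/2).
\]
\item[(5).] For a minimizer on $\Omega\subset\R^n$, we set $\Theta_u(x,r):=r^{2-n}\mathcal E(u;B_r(x))$. The density of $u$ at $x$ is $\Theta_u(x):=\lim_{r\to0}\Theta_u(x,r)$.
\end{itemize}

\section{The polar map and a moving-center variation}\label{sec polar}
In this section and the next, $\varphi$ and $f$ are as in Theorem \ref{thm A}, and $\psi:=\varphi\circ f$. We write $f([\xi])=[\PP(\xi)]$, where the two components of $\PP:\C^2\to\C^2$ are homogeneous polynomials of degree $d$ with no common zero except the origin. The \emph{polar} of $\PP$ is
\[
\PP(\xi;\eta):=\frac1d\big(\eta_1\partial_1\PP(\xi)+\eta_2\partial_2\PP(\xi)\big).
\]
It is homogeneous of degree $d-1$ in $\xi$ and linear in $\eta$. By Euler's identity, $\PP(\xi;\xi)=\PP(\xi)$. Let
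\[
Z:=\big\{([\xi],[\eta]):\PP(\xi;\eta)=0\big\},\qquad F([\xi],[\eta]):=\varphi\big([\PP(\xi;\eta)]\big).
\]
Then $F$ is smooth on $(\Sp^2\times\Sp^2)\setminus Z$ and $F(p,p)=\psi(p)$. For $a\in\Sp^2$, we define
\[
u_a(x):=F\Big(\frac{x}{|x|},\frac{x-a}{|x-a|}\Big).
\]

\begin{lem}\label{lem Z}
The set $Z$ is finite and does not meet the diagonal. For almost every $a\in\Sp^2$, the map $u_a$ is smooth on $\R^3\setminus\{0,a\}$ and belongs to $H^1_{\rm loc}(\R^3;N)$.
\end{lem}

\begin{proof}
For $\xi\neq0$, the linear map $\PP(\xi;\cdot)$ sends $\xi$ to $\PP(\xi)\ne0$. Its kernel is therefore at most a line, and this line differs from $[\xi]$. Its determinant is a homogeneous polynomial in $\xi$, which is not identically zero because $f$ is not constant. This proves the first assertion.

Suppose $a$ does not lie in the real span of $p$ and $q$ for any $(p,q)\in Z$. This excludes only a subset of finitely many great circles. Let $(p,q)$ be in the closure of the image of $x\mapsto\big(\frac x{|x|},\frac{x-a}{|x-a|}\big)$. If it is a limit along a bounded sequence of points $x$, then $a$ is in the span of $p$ and $q$; note that $q=-a$ when $x\to0$, and $p=a$ when $x\to a$. Otherwise $p=q$. So this closure is a compact set disjoint from $Z$, and $|\nabla u_a|\le C_a(|x|^{-1}+|x-a|^{-1})$.
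\end{proof}

The quantity to be studied is the averaged change of energy
\[
\mathcal W(\rho):=\fint_{\Sp^2}\mathcal E(u_a;B_\rho)\dd\sigma(a)-\mathcal E(\widehat\psi;B_\rho).
\]

\begin{lem}[\bf Averaged moving-center variation]\label{lem move}
If $\widehat\psi$ is a minimizer, then $\liminf_{\rho\to\infty}\mathcal W(\rho)\ge0$.
\end{lem}

\begin{proof}
Fix a smooth function $\chi:\R^3\to[0,1]$ that equals $1$ on $B_1$ and $0$ outside $B_2$. For $1\le|y|\le2$ and small $\beta\in\R^3$, set
\[
V(y,\beta):=F\Big(\frac y{|y|},\frac{y-\chi(y)\beta}{|y-\chi(y)\beta|}\Big),\qquad E(\beta):=\int_{B_2\setminus B_1}|\nabla_yV(y,\beta)|^2\dd y .
\]
Since $F$ is smooth near the diagonal, $E$ is smooth near $\beta=0$.

Let $\rho$ be large and let $a$ be as in Lemma \ref{lem Z}. The map that equals $u_a$ on $B_\rho$ and $V(x/\rho,a/\rho)$ on $B_{2\rho}\setminus B_\rho$ lies in $H^1(B_{2\rho};N)$, and it has the trace of $\widehat\psi$. Minimality gives
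\[
\mathcal E(\widehat\psi;B_\rho)+\rho E(0)\le\mathcal E(u_a;B_\rho)+\rho E(a/\rho).
\]
When we average over $a$, the linear term in the Taylor expansion of $E$ cancels. Hence $\mathcal W(\rho)\ge-C/\rho$.
\end{proof}

\section{An energy identity}\label{sec id}
Let $A:=\frac12\int_{\Sp^2}|\nabla\varphi|^2\dd\sigma$ be the area of $\varphi$, and let $\mu:=(2A)^{-1}|\nabla\varphi|^2\sigma$. Thus $\mu$ is a probability measure with a smooth density. For $w\in\Sp^2$ and $\xi\in\Sp^3$ with $f([\xi])\ne w$, define
\[
X_w(\xi):=\frac{\ell_w\big(\PP(\xi;\xi^\perp)\big)}{\ell_w\big(\PP(\xi)\big)} .
\]
Finally, define $\Phi:[0,\infty)\to\R$ by $\Phi(0)=0$ and
\begin{equation}\label{def Phi}
\Phi'\big(\tan(\lambda/2)\big)=\frac{\Gamma(\lambda)}{(1-\cos\lambda)^2},\qquad
\Gamma(\lambda):=(2+\cos\lambda)\sin\lambda-\lambda(1+2\cos\lambda),
\end{equation}
for $0<\lambda<\pi$. The goal of this section is the following formula.

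\begin{prop}\label{prop id}
With $\Phi_0:=\int_0^\infty\Phi'(t)(1+t^2)^{-1}\dd t$, we have
\[
\lim_{\rho\to\infty}\mathcal W(\rho)=A\int_{\Sp^2}\Big(\int_{\Sp^3}\Phi\big(|X_w(\xi)|\big)\dd\xi-\Phi_0\Big)\dd\mu(w).
\]
\end{prop}

We begin with the elementary properties of $\Phi$ and $X_w$.

\begin{lem}[\bf Convexity]\label{lem Phi}
The derivative $\Phi'$ is positive, bounded and strictly increasing on $(0,\infty)$. Consequently, $z\mapsto\Phi(|z|)$ is strictly convex on $\C$.
\end{lem}

\begin{proof}
We have $\Gamma(0)=0$ and
\[
\Gamma'(\lambda)=2\sin\lambda\,(\lambda-\sin\lambda)=\kappa(\lambda)\,\frac{\mathrm d}{\mathrm d\lambda}(1-\cos\lambda)^2,
\qquad \kappa(\lambda):=\frac{\lambda-\sin\lambda}{1-\cos\lambda}.
\]
So $\Phi'(\tan(\lambda/2))$ is the mean of $\kappa$ over $(0,\lambda)$ with respect to a fixed positive weight. The function $\kappa$ is positive and bounded on $(0,\pi)$. It is strictly increasing, because
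\[
(1-\cos\lambda)^2\kappa'(\lambda)=2-2\cos\lambda-\lambda\sin\lambda=2\sin\lambda\,\Big(\tan\frac\lambda2-\frac\lambda2\Big)>0 .
\]
Its mean therefore has the same three properties. Finally, a strictly increasing and strictly convex function of the Euclidean norm is strictly convex.
\end{proof}

For $p\in\Sp^2$, put $X^p(\xi):=\ell_p(\xi^\perp)/\ell_p(\xi)$. For $t\geq0$, put
\[
M(t):=(\mathrm d\xi\otimes\mu)\big\{(\xi,w):|X_w(\xi)|>t\big\}.
\]

\begin{lem}\label{lem X}
Let $p_1,\dots,p_d$ be the points of $f^{-1}(w)$, listed with multiplicity.
\begin{itemize}
\item[$(1).$] It holds $X_w=\frac1d\sum_{j=1}^dX^{p_j}$.
\item[$(2).$] The set $\{\xi:|X^p(\xi)|>t\}$ has measure $(1+t^2)^{-1}$. If $p\ne p'$, then $X^p(\xi)\ne X^{p'}(\xi)$ wherever both are defined.
\item[$(3).$] The function $M$ is continuous and non-increasing, $M(0)=1$, and $\int_0^\infty M\le\pi/2$.
\end{itemize}
\end{lem}

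\begin{proof}
The polynomial $\ell_w\circ\PP$ is a non-zero multiple of $\prod_j\ell_{p_j}$. Its logarithmic derivative in the direction $\xi^\perp$ is $d\,X_w(\xi)$, which gives (1).

We have $|X^p(\xi)|=\cot\big(\frac12\dist(p,[\xi])\big)$, and a cap of radius $\vartheta$ has normalized area $\sin^2(\vartheta/2)$. This gives the first part of (2). The second part holds because $\ell_p,\ell_{p'}$ are linearly independent and $\xi,\xi^\perp$ is a basis of $\C^2$.

By (1), $X_w$ is unbounded near $p_1$. Hence, for each $t\geq 0$, the real-analytic function
\[
\xi\mapsto\big|\ell_w(\PP(\xi;\xi^\perp))\big|^2-t^2\big|\ell_w(\PP(\xi))\big|^2
\]
does not vanish identically on $\Sp^3$, and $\{|X_w|=t\}$ is a null set. Thus $M$ is continuous and $M(0)=1$. Lastly, (1) and (2) give $\int|X_w|\dd\xi\le\int_0^\infty(1+t^2)^{-1}\dd t=\pi/2$.
\end{proof}

Next, we express the metric through its logarithmic potential. Define
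\[
\mathcal U(v):=\int_{\Sp^2}\log|\ell_w(v)|\dd\mu(w)\quad\text{for }v\in\C^2\setminus\{0\},
\]
and
\[
G([\xi],[\eta]):=\mathcal U\big(\PP(\xi;\eta)\big)\quad\text{for }\xi,\eta\in\Sp^3 .
\]
Since $\mathcal U(\tau v)=\mathcal U(v)+\log|\tau|$ for $\tau\in\C\setminus\{0\}$, the function $G$ is well defined outside $Z$.

\begin{lem}\label{lem Levi}
The function $G$ is smooth outside $Z$. For every tangent vector $v=(v_1,v_2)$ of $\Sp^2\times\Sp^2$ at a point outside $Z$,
\begin{equation}\label{Levi}
|\mathrm dF(v)|^2=\frac A{2\pi}\Big(\nabla^2G(v,v)+\nabla^2G(Jv,Jv)+\frac{d-1}2|v_1|^2+\frac12|v_2|^2\Big).
\end{equation}
\end{lem}

\begin{proof}
In the affine coordinate $z$, let $m(z)$ be the Lebesgue density of $\mu$. By conformality, $\varphi$ pulls the metric of $N$ back to $A\,m(z)|\mathrm dz|^2$. On the other hand,
\[
\mathcal U(1,z)=\int\log|z-z'|\dd\mu(z')+\text{const},\qquad\text{so that}\qquad\Delta_z\,\mathcal U(1,z)=2\pi m(z).
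\]
The same holds in the other affine chart. Hence $\mathcal U$ is smooth, and every holomorphic curve $\tau\mapsto V(\tau)\in\C^2\setminus\{0\}$ satisfies
\begin{equation}\label{curve}
\big|\partial_{\mathrm{Re}\,\tau}\,\varphi([V(\tau)])\big|^2=\frac A{2\pi}\,\Delta_\tau\,\mathcal U(V(\tau)).
\end{equation}

Let the base point be $([\xi],[\eta])$ with $\xi,\eta\in\Sp^3$. Choose $c_1,c_2\in\C$ so that the holomorphic curve
\[
\zeta(\tau):=\big([\xi+\tau c_1\xi^\perp],[\eta+\tau c_2\eta^\perp]\big)
\]
has $\partial_{\mathrm{Re}\,\tau}\zeta(0)=v$. Then $|v_i|=2|c_i|$. For $V(\tau):=\PP(\xi+\tau c_1\xi^\perp;\eta+\tau c_2\eta^\perp)$, homogeneity gives
\[
\mathcal U(V(\tau))=G(\zeta(\tau))+\frac{d-1}2\log(1+|c_1\tau|^2)+\frac12\log(1+|c_2\tau|^2).
\]
A holomorphic curve in a K\"ahler manifold is harmonic, so $\Delta_\tau(G\circ\zeta)(0)=\nabla^2G(v,v)+\nabla^2G(Jv,Jv)$. Now \eqref{Levi} follows from \eqref{curve} at $\tau=0$.
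\end{proof}

Let $\mathscr D:=\{\dist(p,q):(p,q)\in Z\}$, a finite subset of $(0,\pi]$. The group $\SO(3)$ acts transitively on the pairs at a given distance. We can thus define a function $h$ on $[0,\pi)\setminus\mathscr D$ by
\[
\overline G(p,q):=\int_{\SO(3)}G(Rp,Rq)\dd R=h\big(\dist(p,q)\big).
\]
The function $\overline G$ is smooth wherever $\dist(p,q)\notin\mathscr D$. Restricting it to a great circle, we see that $h$ is smooth outside $\mathscr D$ and extends to a smooth even function near $0$.

\begin{lem}[\bf The averaged potential]\label{lem h}
For $\delta\in(0,\pi)$, let
\[
b(\delta):=M(t)-\frac1{1+t^2},\qquad t=\cot(\delta/2).
\]
Then $b(\delta)=\sin\delta\;h'(\delta)$ for $\delta\notin\mathscr D$. The function $b$ is absolutely continuous on $(0,\pi)$, with $b'\in L^1(0,\pi)$. Moreover, $b(\delta)\to0$ as $\delta\to\pi$, while $b=O(\delta^2)$ and $b'=O(\delta)$ as $\delta\to0$.
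\end{lem}

\begin{proof}
Let $\eta=\cos(\delta/2)\,\xi+e^{i\theta}\sin(\delta/2)\,\xi^\perp$. When $\xi$ and $\theta$ are uniformly distributed, the pair $([\xi],[\eta])$ is uniformly distributed among the pairs at distance $\delta$. The polar is linear in $\eta$, so
\[
\ell_w\big(\PP(\xi;\eta)\big)=\ell_w\big(\PP(\xi)\big)\cos(\delta/2)\,\big(1+e^{i\theta}X_w(\xi)/t\big).
\]
The mean of $\log|1+e^{i\theta}z|$ over $\theta$ is $\log^+|z|$. Since $\log|\ell_w(\PP(\xi;\eta))|$ is bounded above, we may integrate in any order. We obtain
\begin{align*}
h(\delta)&=h(0)+\log\cos\frac\delta2+\iint\log^+\frac{|X_w(\xi)|}t\dd\xi\dd\mu(w)\\
&=h(0)+\log\cos\frac\delta2+\int_t^\infty\frac{M(\tau)}\tau\dd\tau .
\end{align*}
We differentiate, using $\mathrm dt/\mathrm d\delta=-t/\sin\delta$. This yields $\sin\delta\;h'(\delta)=M(t)-\sin^2(\delta/2)=b(\delta)$.

The function $\delta\mapsto M(\cot(\delta/2))$ is bounded, monotone and continuous by Lemma \ref{lem X}. By the identity just proved, it is smooth outside the finite set $\mathscr D$. It is therefore absolutely continuous with integrable derivative. The limit at $\pi$ follows from $M(0)=1$. The behavior at $0$ follows because $h$ is smooth and even there.
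\end{proof}

We now fix a unit vector $e\in\R^3$. For $x$ outside the axis $\R e$, write
\[
r_1:=|x|,\qquad r_2:=|x-e|,\qquad p:=\frac x{r_1},\qquad q:=\frac{x-e}{r_2},\qquad\delta:=\dist(p,q)\in(0,\pi).
\]
Since $u_{Re}(Rx)=F(Rp,Rq)$, Tonelli's theorem gives
\begin{equation}\label{avg}
\fint_{\Sp^2}\mathcal E(u_a;B_\rho)\dd\sigma(a)=\int_{B_\rho}\mathfrak e(x)\dd x,\qquad
\mathfrak e(x):=\int_{\SO(3)}\big|\nabla_x\big[F(Rp,Rq)\big]\big|^2\dd R .
\end{equation}

\begin{lem}[\bf The averaged energy density]\label{lem density}
If $\delta\notin\mathscr D$, then
\[
\mathfrak e(x)=\frac A{2\pi}\Big(\frac{d-1}{r_1^2}+\frac1{r_2^2}+\mathcal L(x)\Big),
\]
where
\begin{equation}\label{def L}
r_1^2r_2^2\,\mathcal L(x)=\frac{2b'(\delta)}s\big(1-(1-c)r_1r_2\big)-2b(\delta)\,r_1r_2 .
\end{equation}
\end{lem}

\begin{proof}
Rotations act on $\Sp^2\times\Sp^2$ by holomorphic isometries. Averaging \eqref{Levi} over $\SO(3)$ therefore replaces $G$ by $\overline G=h(\delta)$. Put
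\[
H(v):=\nabla^2\overline G(v,v)+\nabla^2\overline G(Jv,Jv).
\]
Let $\nu:=(p\times q)/s$, and let $e_1$ and $e_2$ be the unit tangents at $p$ and $q$ of the shortest geodesic from $p$ to $q$. Then $Je_1=Je_2=\nu$ and $e_1\cdot e_2=c$.

Along the geodesic of $\Sp^2\times\Sp^2$ with initial velocity $(a_1e_1,a_2e_2)$, the distance $\delta$ is affine with slope $a_2-a_1$. Along the geodesic with initial velocity $(a_1\nu,a_2\nu)$, we have at time $\tau$
\[
\cos\delta(\tau)=c\cos(a_1\tau)\cos(a_2\tau)+\sin(a_1\tau)\sin(a_2\tau).
\]
Hence $\delta'(0)=0$ and $\delta''(0)=\big((a_1^2+a_2^2)c-2a_1a_2\big)/s$. It follows that
\begin{equation}\label{H}
H(a_1e_1,a_2e_2)=H(a_1\nu,a_2\nu)=(a_1^2+a_2^2)\Big(h''+\frac cs\,h'\Big)-2a_1a_2\Big(h''+\frac{h'}s\Big).
\end{equation}

The derivative of $x\mapsto(p,q)$ in the direction $\nu$ is $(\nu/r_1,\nu/r_2)$. In a direction $y\perp\nu$, it is $\big((y\cdot e_1)e_1/r_1,\,(y\cdot e_2)e_2/r_2\big)$. We sum over an orthonormal basis of $\R^3$ that contains $\nu$. The last two terms of \eqref{Levi} contribute $(d-1)r_1^{-2}+r_2^{-2}$. By \eqref{H}, the form $H$ contributes
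\[
\mathcal L=2\Big(\frac1{r_1^2}+\frac1{r_2^2}\Big)\Big(h''+\frac cs\,h'\Big)-\frac{2(1+c)}{r_1r_2}\Big(h''+\frac{h'}s\Big).
\]
Since $b=sh'$, we have
\[
h''+\frac cs\,h'=\frac{b'}s,\qquad(1+c)\Big(h''+\frac{h'}s\Big)=(1+c)\frac{b'}s+b .
\]
Together with the law of cosines $r_1^2+r_2^2=1+2c\,r_1r_2$, this gives \eqref{def L}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop id}]
The proof has three steps.

\vspace{0.3pc}\noindent\textbf{Step 1. Integrability of $\mathcal L$.} Let $\alpha$ be the angle between $x$ and $e$, and let $\theta$ be the azimuthal angle about $e$. The triangle with vertices $0,e,x$ has the angle $\alpha$ at $0$ and the angle $\delta$ at $x$. Hence $0<\alpha<\lambda$ and
\[
r_1=\frac{\sin(\alpha+\delta)}s,\qquad r_2=\frac{\sin\alpha}s .
\]
We have $\mathrm dx=r_1^2\sin\alpha\dd r_1\dd\alpha\dd\theta$ and $|\partial r_1/\partial\delta|=\sin\alpha/s^2$. In the coordinates $(\alpha,\delta,\theta)$, therefore,
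\begin{equation}\label{vol}
\mathrm dx=r_1^2r_2^2\dd\alpha\dd\delta\dd\theta .
\end{equation}
Fix a small $\delta_0>0$. For $\delta<\delta_0$, the right-hand side of \eqref{def L} is bounded, by Lemma \ref{lem h} and the inequality $r_1r_2\le s^{-2}$. For $\delta\ge\delta_0$, the lengths $r_1,r_2$ are bounded. The right-hand side of \eqref{def L} is then at most $C(|b'|/s+1)$ in absolute value, while $\alpha$ ranges over an interval of length $\lambda\le Cs$. Since $b'\in L^1(0,\pi)$, we conclude that $\mathcal L\in L^1(\R^3)$.

\vspace{0.3pc}\noindent\textbf{Step 2. Removal of the divergent part.} The map $\psi$ is weakly conformal with area $dA$. Hence
\[
\mathcal E(\widehat\psi;B_\rho)=2dA\rho=\frac A{2\pi}\int_{B_\rho}\frac d{r_1^2}\dd x .
\]
The sets $B_\rho\setminus B_\rho(-e)$ and $B_\rho(-e)\setminus B_\rho$ have the same volume, of order $\rho^2$. On both of them, $|x|^{-2}=\rho^{-2}+O(\rho^{-3})$. Thus $\int_{B_\rho}(r_2^{-2}-r_1^{-2})\dd x=O(\rho^{-1})$. By \eqref{avg}, Lemma \ref{lem density} and Step 1,
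\begin{equation}\label{limit}
\lim_{\rho\to\infty}\mathcal W(\rho)=\frac A{2\pi}\int_{\R^3}\mathcal L\dd x .
\end{equation}

\vspace{0.3pc}\noindent\textbf{Step 3. Evaluation of the integral.} We have
\[
I(\delta):=\int_0^\lambda r_1r_2\dd\alpha=\frac1{s^2}\int_0^\lambda\sin\alpha\,\sin(\lambda-\alpha)\dd\alpha=\frac{s+\lambda c}{2s^2}.
\]
By \eqref{def L}, \eqref{vol} and \eqref{limit},
\[
\lim_{\rho\to\infty}\mathcal W(\rho)=A\int_0^\pi\big(k\,b'-2I\,b\big)\dd\delta,\qquad
k(\delta):=\frac{2\big(\lambda-(1-c)I\big)}s=\frac{\lambda(2+c)-s}{s(1+c)} .
\]
As $\delta\to0$, we have $k=O(\delta^{-1})$. As $\delta\to\pi$, the function $k$ stays bounded, because $0\le I\le\lambda$ for $\delta\ge\pi/2$. By Lemma \ref{lem h}, the product $kb$ tends to zero at both ends, so we can integrate by parts. Differentiation gives
\[
k'=\frac{\lambda(1-3c-c^2)-3s}{s^2(1+c)} .
\]
Since $s=\sin\lambda$ and $c=-\cos\lambda$, we obtain
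\[
-k'-2I=\frac{(2-c)s-\lambda(1-2c)}{s^2(1+c)}=\frac{\Gamma(\lambda)}{(1+\cos\lambda)(1-\cos\lambda)^2}.
\]
We substitute $t=\tan(\lambda/2)$, for which $\mathrm dt=\mathrm d\lambda/(1+\cos\lambda)$. In view of \eqref{def Phi},
\[
\lim_{\rho\to\infty}\mathcal W(\rho)=A\int_0^\infty\Phi'(t)\Big(M(t)-\frac1{1+t^2}\Big)\dd t .
\]
Both terms are integrable by Lemmas \ref{lem Phi} and \ref{lem X}. The layer-cake formula gives
\[
\int_0^\infty\Phi'(t)M(t)\dd t=\iint\Phi\big(|X_w(\xi)|\big)\dd\xi\dd\mu(w),
\]
and the proposition follows.
\end{proof}

\section{Structure of the singularities}

\subsection{Exclusion of multiple covers}
\begin{proof}[Proof of Theorem \ref{thm A}]
By Lemma \ref{lem X}(2), we have $\int\Phi(|X^p|)\dd\xi=\Phi_0$ for every $p\in\Sp^2$.

Let $w$ be a regular value of $f$. Its fiber consists of $d\ge2$ distinct points $p_1,\dots,p_d$. By Lemma \ref{lem X}, for almost every $\xi$ the number $X_w(\xi)$ is the mean of the $d$ distinct numbers $X^{p_j}(\xi)$. The strict convexity in Lemma \ref{lem Phi} then gives
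\[
\int_{\Sp^3}\Phi(|X_w|)\dd\xi<\frac1d\sum_{j=1}^d\int_{\Sp^3}\Phi(|X^{p_j}|)\dd\xi=\Phi_0 .
\]
The map $f$ has finitely many critical values, and $\mu$ has no atoms. Proposition \ref{prop id} therefore shows that $\lim_{\rho\to\infty}\mathcal W(\rho)<0$. By Lemma \ref{lem move}, $\widehat\psi$ is not a minimizer.
\end{proof}

\subsection{Tangent maps into surfaces}
From now on, $N$ is as in Theorem \ref{thm B}. The next lemma is classical. Its first part is the infinitesimal form of the moving-center variation in \cite{BCL86,TY26}. Its second part concerns the normalization introduced by Hersch \cite{H70}.

\begin{lem}\label{lem bal}\
\begin{itemize}
\item[$(1).$] If $\widehat\psi$ is a minimizer on $\R^3$, then $\psi$ is balanced.
\item[$(2).$] If $\psi_1,\psi_2:\Sp^2\to N$ are balanced conformal covering maps, then $\psi_2=\psi_1\circ Q$ for some $Q\in\mathrm O(3)$.
\end{itemize}
\end{lem}

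\begin{proof}
A minimizer $u$ is stationary, so
\[
\int|\nabla u|^2\operatorname{div}Y-2\sum_{i,j}\partial_iu\cdot\partial_ju\;\partial_iY_j=0\qquad\text{for all }Y\in C_c^\infty(\R^3;\R^3).
\]
Take $u=\widehat\psi$ and $Y=\chi(|x|)\,a$, where $a\in\R^3$ and $\chi$ is a cutoff equal to $1$ near $0$. The second term vanishes because $\partial_r\widehat\psi=0$. The first integrates to $-\int_{\Sp^2}(a\cdot y)|\nabla\psi|^2\dd\sigma$. This proves (1).

For (2), lifting gives $\psi_2=\psi_1\circ T$ for a conformal diffeomorphism $T$ of $\Sp^2$. Write $T=Q_1\circ D\circ Q_2$, where $Q_1,Q_2\in\mathrm O(3)$ and $D$ is a dilation $z\mapsto\kappa z$ with $\kappa\ge1$. The energy measures of $\psi_2\circ Q_2^{-1}$ and $\psi_1\circ Q_1$ both have center of mass zero, and $D$ pushes the first one forward to the second. If $\kappa>1$, then $D$ moves every point other than the two poles strictly toward one pole. This changes the center of mass of a non-zero measure without atoms. Hence $\kappa=1$.
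\end{proof}

\begin{proof}[Proof of Items (1)--(3) in Theorem \ref{thm B}]\

\vspace{0.3pc}\noindent\textbf{Proof of Item (1).} Let $\widehat\psi$ be a non-constant minimizing tangent map, and let $\varphi:\Sp^2\to N$ be a conformal covering map. The lift of $\psi$ to the universal cover is a harmonic map from $\Sp^2$ to an oriented surface, so it is holomorphic or anti-holomorphic \cite{EW76}. After composing $\varphi$ with a reflection if necessary, we have $\psi=\varphi\circ f$ with $f$ rational. Theorem \ref{thm A} gives $\deg f=1$. Thus $\psi$ is a conformal covering map. By Lemma \ref{lem bal}, it is balanced, and this determines it up to $\mathrm O(3)$.

It remains to produce one non-constant minimizing tangent map. Let $u$ minimize the energy on $B_1$ with boundary datum $\varphi$. By Lemma \ref{lem std}(4), $u$ is smooth near $\partial B_1$. Since $\varphi$ is not null-homotopic, $u$ has a singular point in $B_1$. Any tangent map at that point is non-constant and minimizing. We call its link $\psi_N$. All the maps $\widehat\psi_N\circ Q$ are then minimizers as well.

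\vspace{0.3pc}\noindent\textbf{Proof of Item (2).} At a singular point, a sequence of rescalings converges to some $\widehat\psi_N\circ Q$. The convergence is strong in $H^1_{\rm loc}$ and uniform on $\Sp^2$. Hence the density is $\int_{\Sp^2}|\nabla\psi_N|^2\dd\sigma=2A_N$. The singular point is isolated, so the restriction of $u$ to any small sphere about it is homotopic to a covering map. Such a map generates $\pi_2(N)$.

\vspace{0.3pc}\noindent\textbf{Proof of Item (3).} Let $u$ be a non-constant minimizer on $\R^3$. By Lemma \ref{lem std}(1) and (5), $\Theta_u(x,r)$ increases, as $r\to\infty$, to a finite positive limit that does not depend on $x$. A sequence $u(r_k\,\cdot)$ with $r_k\to\infty$ converges to a non-constant minimizing tangent map. By Item (1), the limit of $\Theta_u(x,r)$ equals $2A_N$, and $u|_{\partial B_{r_k}}$ is not null-homotopic for large $k$. So $u$ has a singular point $x_0$, whose density is $2A_N$ by Item (2). It follows that $\Theta_u(x_0,\cdot)$ is constant. Therefore $u$ is $0$-homogeneous about $x_0$, and Item (1) applies.

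Suppose that no constant $c_N$ exists. After rescaling, we find minimizers on balls $B_{R_k}$, with $R_k\to\infty$, that are singular at $0$ and at a point of $\Sp^2$. By Lemma \ref{lem std}(2) and (5), a subsequence converges to a minimizer on $\R^3$ with two singular points. This contradicts what we have just proved.
\end{proof}

\subsection{The singular set in higher dimensions}
Let $n\ge4$. Denote by $\mathscr C$ the compact family of maps $\widehat\psi_N\circ\Pi$, where $\Pi:\R^n\to\R^3$ is linear and $\Pi\Pi^\top$ is the identity. These maps share the same density $\Theta_*$ at the origin. For a minimizer $u$, let $\mathscr T(u)$ be the set of points at which some tangent map belongs to $\mathscr C$. By Item (1) and Lemma \ref{lem std}(3),
\begin{equation}\label{top}
\dim_{\mathscr H}\big(\sing u\setminus\mathscr T(u)\big)\le n-4,\qquad\Theta_u=\Theta_*\ \text{ on }\mathscr T(u).
\end{equation}

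\begin{proof}[Proof of Item (4) in Theorem \ref{thm B}]
We follow \cite{HL90,M20}.

\vspace{0.3pc}\noindent\textbf{Step 1.} \emph{If minimizers $u_k$ converge in $H^1_{\rm loc}$ to $\widehat\psi_N\circ\Pi$, then every $y\in\ker\Pi$ is a limit of points of $\mathscr T(u_k)$.}

Fix $\varepsilon>0$. Consider the three-dimensional balls of radius $\varepsilon$ that are orthogonal to $\ker\Pi$ and centered in $\ker\Pi\cap\overline{B_\varepsilon(y)}$. On the union of their boundaries, $u_k$ converges uniformly. For large $k$, the restriction of $u_k$ to each boundary is thus not null-homotopic, and each ball contains a singular point of $u_k$. So $\sing u_k\cap B_{2\varepsilon}(y)$ projects onto an $(n-3)$-dimensional ball. By \eqref{top}, it meets $\mathscr T(u_k)$.

\vspace{0.3pc}\noindent\textbf{Step 2.} \emph{There is $\varepsilon_0>0$ such that a minimizing tangent map $V$ with $\Theta_V(0)=\Theta_*$ and $\dist_{L^2(B_1)}(V,\mathscr C)\le\varepsilon_0$ belongs to $\mathscr C$.}

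Otherwise, there are such maps $V_k\notin\mathscr C$ converging in $H^1_{\rm loc}$ to some $\widehat\psi_N\circ\Pi$. Apply Step 1 to the vectors of a basis of $\ker\Pi$. For large $k$, the map $V_k$ has density $\Theta_*$ at $n-3$ linearly independent points. Lemma \ref{lem std}(3) and Item (1) give $V_k\in\mathscr C$, a contradiction.

\vspace{0.3pc}\noindent\textbf{Step 3.} Fix $x_0\in\mathscr T(u)$, and let $\Sigma:=\{\Theta_u\ge\Theta_*\}$. This set is relatively closed and contains $\mathscr T(u)$. Put
\[
\mathfrak d(y,r):=\dist_{L^2(B_1)}\big(u(y+r\,\cdot),\mathscr C\big).
\]
\emph{We claim that $\mathfrak d(y,r)\to0$ as $y\to x_0$ in $\Sigma$ and $r\to0$.}

By monotonicity and the continuity of $\Theta_u(\cdot,r)$, we have $\Theta_u(y,r)\to\Theta_*$ in this limit. So every limit of the maps $u(y+r\,\cdot)$ is a minimizing tangent map of density $\Theta_*$. Let $\varepsilon\in(0,\varepsilon_0)$. By Step 2, there is $r_\varepsilon>0$ such that
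\[
\mathfrak d(y,r)\notin[\varepsilon,\varepsilon_0]\qquad\text{for }y\in\Sigma\cap B_{r_\varepsilon}(x_0)\text{ and }r\le r_\varepsilon .
\]
Since $x_0\in\mathscr T(u)$, there is $r_*\le r_\varepsilon$ with $\mathfrak d(x_0,r_*)<\varepsilon$. Then $\mathfrak d(y,r_*)<\varepsilon$ for all $y$ near $x_0$. By continuity in $r$, we have $\mathfrak d(y,r)<\varepsilon$ for all $r\le r_*$ and all $y\in\Sigma$ near $x_0$. The claim follows.

\vspace{0.3pc}\noindent\textbf{Step 4.} Let $\eta\in(0,\frac18)$. By Steps 1 and 3 and Lemma \ref{lem std}(2), there is $\rho>0$ with the following property. For $y\in\Sigma\cap B_\rho(x_0)$ and $r\le\rho$, there is an $(n-3)$-plane $\Lambda$ through $y$ such that
\[
\dist(\cdot,\Lambda)\le\eta r\ \text{ on }\sing u\cap B_r(y),\qquad
\dist(\cdot,\Sigma)\le\eta r\ \text{ on }\Lambda\cap B_r(y).
\]
Suppose $x\in\sing u\setminus\Sigma$ is close to $x_0$. Take a nearest point $y\in\Sigma$ and $r=2|x-y|$. The two inequalities give $\dist(x,\Sigma)\le2\eta r<|x-y|$, which is impossible. So $\sing u=\Sigma$ near $x_0$. If $\eta$ is small enough, Lemma \ref{lem Reif} shows that $\sing u$ is an $(n-3)$-dimensional $C^{0,\gamma}$ submanifold near $x_0$.

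The points of $\sing u$ with this last property form a relatively open subset that contains $\mathscr T(u)$. By \eqref{top}, the remaining points form a relatively closed set of dimension at most $n-4$.
\end{proof}

\appendix
\section{Standard facts on minimizers}
We collect the known results used above. Items (1)--(3) below are from \cite{SU82,Lu88}; see also \cite[Chapters 2 and 3]{S96a}. Item (4) is from \cite{SU83}. For Item (5), see \cite{HKL88}, \cite[Section 6]{HL87} and \cite{MMS24}.

\begin{lem}\label{lem std}
Let $u$ be a minimizer from $\Omega\subset\R^n$ to a closed manifold $N$.
\begin{itemize}
\item[$(1).$] The function $\Theta_u(x,\cdot)$ is non-decreasing. If it is constant, then $u$ is $0$-homogeneous about $x$. The density $\Theta_u$ is upper semicontinuous, and $\sing u=\{\Theta_u>0\}$. When $n=3$, the set $\sing u$ is discrete.
\item[$(2).$] A sequence of minimizers with locally bounded energies has a subsequence that converges strongly in $H^1_{\rm loc}$ to a minimizer. On each compact subset of the regular set of the limit, the maps of this subsequence are eventually smooth and converge uniformly. In particular, tangent maps exist and are minimizing tangent maps.
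\item[$(3).$] If $V$ is a non-constant minimizing tangent map, then $\{y:\Theta_V(y)=\Theta_V(0)\}$ is a linear subspace of dimension at most $n-3$, and $V$ is invariant under translations along it. If the dimension is $n-3$, then $V$ restricts to a minimizing tangent map on the orthogonal complement. The singular points of $u$ that have no tangent map of this kind form a set of Hausdorff dimension at most $n-4$.
\item[$(4).$] A map that minimizes the energy on a ball with smooth Dirichlet data is smooth near the boundary.
\item[$(5).$] If $\pi_1(N)$ is finite, then $\Theta_u(x,r)\le C(n,N)$ whenever $B_{2r}(x)\subset\Omega$.
\end{itemize}
\end{lem}

We also use Reifenberg's theorem \cite{R60}; see \cite{DT12} for the H\"older estimate.

\begin{lem}[\bf Topological disk theorem]\label{lem Reif}
For $\gamma\in(0,1)$ and $1\le m<n$, there is $\eta>0$ with the following property. Let $\Sigma\subset\R^n$ be closed, $x_0\in\Sigma$ and $\rho>0$. Suppose that for all $y\in\Sigma\cap B_\rho(x_0)$ and $r\le\rho$ there is an $m$-plane $\Lambda$ through $y$ such that $\dist(\cdot,\Lambda)\le\eta r$ on $\Sigma\cap B_r(y)$ and $\dist(\cdot,\Sigma)\le\eta r$ on $\Lambda\cap B_r(y)$. Then a neighborhood of $x_0$ in $\Sigma$ is the image of an open subset of $\R^m$ under a homeomorphism which, together with its inverse, is of class $C^{0,\gamma}$.
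\end{lem}

\begin{thebibliography}{99}
\bibitem{ABL88} F. Almgren, W. Browder and E. H. Lieb. Co-area, liquid crystals, and minimal surfaces. In \emph{Partial Differential Equations (Tianjin, 1986)}, Lecture Notes in Math. 1306, pages 1--22. Springer, 1988.
\bibitem{AL88} F. Almgren and E. H. Lieb. Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds. \emph{Ann. of Math.}, 128:483--530, 1988.
\bibitem{A00} M. Atiyah. The geometry of classical particles. In \emph{Surveys in Differential Geometry VII}, pages 1--15. International Press, 2000.
\bibitem{BCL86} H. Brezis, J.-M. Coron and E. H. Lieb. Harmonic maps with defects. \emph{Comm. Math. Phys.}, 107:649--705, 1986.
\bibitem{DT12} G. David and T. Toro. Reifenberg parameterizations for sets with holes. \emph{Mem. Amer. Math. Soc.}, 215, 2012.
\bibitem{EW76} J. Eells and J. C. Wood. Restrictions on harmonic maps of surfaces. \emph{Topology}, 15:263--266, 1976.
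\bibitem{F93} A. Fujioka. Minimizing tangent maps from 3-ball to complex projective spaces. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 40, 1993.
\bibitem{GGZ26} M. Gianocca, A. Guerra and D. Ziener. Minimizing tangent maps into complex projective space. arXiv:2610.13214, 2026.
\bibitem{HKL88} R. Hardt, D. Kinderlehrer and F.-H. Lin. Stable defects of minimizers of constrained variational principles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 5:297--322, 1988.
\bibitem{HL87} R. Hardt and F.-H. Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.}, 40:555--588, 1987.
\bibitem{HL90} R. Hardt and F.-H. Lin. The singular set of an energy minimizing map from $B^4$ to $S^2$. \emph{Manuscripta Math.}, 69:275--289, 1990.
\bibitem{H70} J. Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 270:A1645--A1648, 1970.
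\bibitem{L26} X. Li. Isolated singularities of harmonic maps with generic boundary data. arXiv:2609.29994, 2026.
\bibitem{Lu88} S. Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.}, 37:349--367, 1988.
\bibitem{Ma66} M. Marden. \emph{Geometry of Polynomials}, second edition. Amer. Math. Soc., 1966.
\bibitem{MMS24} K. Mazowiecka, M. Mi\'skiewicz and A. Schikorra. On the size of the singular set of minimizing harmonic maps. \emph{Mem. Amer. Math. Soc.}, 2024. arXiv:1811.00515.
\bibitem{MP20} V. Millot and M. Pegon. Minimizing $1/2$-harmonic maps into spheres. \emph{Calc. Var. Partial Differential Equations}, 59, 2020.
\bibitem{M20} M. Mi\'skiewicz. On H\"older regularity of the singular set of energy minimizing harmonic maps into closed manifolds. \emph{Calc. Var. Partial Differential Equations}, 59, 2020. arXiv:1806.08607.
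\bibitem{N06} T. Nakajima. Stability and singularities of harmonic maps into 3-spheres. \emph{Nonlinear Anal.}, 64, 2006.
\bibitem{R60} E. R. Reifenberg. Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type. \emph{Acta Math.}, 104:1--92, 1960.
\bibitem{SU82} R. Schoen and K. Uhlenbeck. A regularity theory for harmonic maps. \emph{J. Differential Geom.}, 17:307--335, 1982.
\bibitem{SU83} R. Schoen and K. Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.}, 18:253--268, 1983.
\bibitem{S96a} L. Simon. \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}. Birkh\"auser, 1996.
\bibitem{S96b} L. Simon. Singularities of geometric variational problems. In \emph{Nonlinear Partial Differential Equations in Differential Geometry}, IAS/Park City Math. Ser. 2. Amer. Math. Soc., 1996.
\bibitem{TY26} H. M. Tai and Y. Yu. Planar degenerate anchoring in Landau--de Gennes energy. arXiv:2602.17233, 2026.
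\end{thebibliography}

\end{document}
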